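\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bone}{\mathbf{1}}
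\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{\bfseries On product-form invariant measures of planar last-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask which directed last-passage percolation models on $\Z^2$ have a product-form invariant measure, when the weights of the two edges entering a vertex may have any joint law. The examples known so far belong to a few families with finitely many parameters. We show that there is an infinite-dimensional family of such models. Invariant product measures without atoms are always exponential tilts of the marginal laws of the weights, and these marginals determine the joint law. For log-concave marginals we give an explicit necessary and sufficient condition for existence. Under a condition on the lower tails, which is automatic in the log-concave case, we compute the limit shape of every such model and prove that the passage time over distance $N$ has variance of order $N^{2/3}$.
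\end{abstract}

\section{Introduction}\label{S1}

Directed last-passage percolation is a basic model of random growth and of queues in series. Let $(u_\bx,v_\bx)$, $\bx\in\Z^2$, be independent copies of a random vector $(u,v)$. Give weight $u_\bx$ to the edge that enters $\bx$ from the left, and weight $v_\bx$ to the edge that enters $\bx$ from below. The passage time $G(\bx)$ is the largest weight of an up-right path from the origin to $\bx$, so that
\begin{equation}\label{eq-rec}
  G(\bx)=\max\{G(\bx-\be_1)+u_\bx,\;G(\bx-\be_2)+v_\bx\}.
\end{equation}
The corner growth model, which has its weights on the vertices, is the case $u=v$. For general weights one expects a curved limit shape and fluctuations of order $|\bx|^{1/3}$.

Exact results are tied to a special feature, often called the Burke property: the recursion \eqref{eq-rec} has stationary solutions with independent increments. The corner growth model has stationary solutions for general weights \cite{GRS17}, but they are of product form, in the sense of Section~\ref{S2a}, only for exponential and geometric weights. This follows from the characterisations of Ferguson \cite{Fer64} and Crawford \cite{Cra66}. For these weights the limit shape and the fluctuations are known \cite{Ros81,Joh00,BCS06}; see \cite{AK21} for the relation between the shape and the correlations of the increments.

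There are further examples with $u\neq v$, built from Bernoulli, geometric and exponential variables \cite{Sep98,Mar09,BC17,Thi16}, see also \cite{McK25}. Independent Gumbel weights, which reproduce a log-gamma polymer \cite{Sep12}, give one more. Each of these families has finitely many parameters, and the available classification results point in the same direction. Chaumont and Noack \cite{CN18} showed, under regularity assumptions, that a polymer with the Burke property in which one weight is a function of the other is one of four beta-gamma models. Croydon and Sasada \cite{CS22} studied the stationary solutions of the zero-temperature limits of these models.

To our knowledge it has remained open whether this rigidity persists for a general joint law of $(u,v)$. We show that it does not. Let $g_1,g_2$ be \emph{any} two non-increasing log-concave probability densities on $(0,\infty)$. Then
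\begin{equation}\label{eq-F}
  F(x,y)=\frac{\int_1^\infty g_1(t\ee^{-x})\,g_2(t\ee^{-y})\,\dd t}{\int_0^\infty g_1(t\ee^{-x})\,g_2(t\ee^{-y})\,\dd t}
\end{equation}
is the distribution function of a vector $(u,v)$ with the Burke property. The limit shape of this model is
\[
  \lim_{N\to\infty}\frac{G(Nm,Nn)}{N}
  =\min_{0<s<1}\left\{m\,\frac{\EE[u\ee^{su}]}{\EE[\ee^{su}]}+n\,\frac{\EE[v\ee^{(1-s)v}]}{\EE[\ee^{(1-s)v}]}\right\},
\]
and $\Var G(Nm,Nn)$ is of order $N^{2/3}$. Uniform densities $g_1,g_2$ give the exponential corner growth model, and exponential densities give independent Gumbel weights.

In Section~\ref{S3} we describe the weight laws that have an invariant product measure without atoms. In Section~\ref{S4} we determine their limit shapes and the order of their fluctuations. Three elementary lemmas are postponed to Section~\ref{S5}.

\section{Preliminaries}\label{S2}

We write $\N=\{0,1,2,\dots\}$ and $\bone=\be_1+\be_2$. Points of the plane are ordered and rounded coordinatewise, $|\bx|$ is the $\ell^1$-norm, and $\hat\bx=\bx/|\bx|$. For $\by\leq\bx$, the largest weight of an up-right path from $\by$ to $\bx$ is $G(\by,\bx)$. The weights $u,v$ are real-valued. Their joint distribution function is $F$, and its marginals are $F_1,F_2$. We put
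\[
  \Lambda_1(s)=\log\EE\,\ee^{su},\qquad \Lambda_2(s)=\log\EE\,\ee^{sv},\qquad
  \lambda_i=\sup\{s\geq0:\Lambda_i(s)<\infty\}.
\]

\subsection{Invariant pairs}\label{S2a}

Consider a solution of \eqref{eq-rec} and a unit square with weights $(u,v)$ at its upper right corner. Let $U$ and $V$ be the increments along the lower and the left side, and set $R=U-V$. The increments along the upper and the right side are
\begin{equation}\label{eq-map}
  U'=\max\{u,\,v+R\},\qquad V'=\max\{u-R,\,v\}.
\end{equation}
A pair $(\mu,\nu)$ of probability laws on $\R$ is \emph{invariant} if $(U',V')\sim\mu\otimes\nu$ whenever $(U,V)\sim\mu\otimes\nu$ is independent of $(u,v)$. We call the pair \emph{continuous} if $\mu$ and $\nu$ have no atoms.

\begin{lemma}\label{lem-cond}
Let $(U,V)\sim\mu\otimes\nu$. The pair $(\mu,\nu)$ is invariant if and only if
\begin{equation}\label{eq-cond}
  \PP(U\leq x\mid R=r)=F(x,x-r),\qquad x\in\R,
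\end{equation}
for almost every $r$ with respect to the law of $R$. If it is invariant and $\EE\,\ee^{cR}<\infty$, then the normalisations of $\ee^{cx}\mu(\dd x)$ and $\ee^{-cy}\nu(\dd y)$ also form an invariant pair.
\end{lemma}

\begin{proof}
We have $U'-V'=R$. Invariance therefore means that $U$ and $U'$ have the same conditional law given $R$, which is \eqref{eq-cond}. A change of measure by a positive function of $R$ leaves the conditional laws given $R$ unchanged.
\end{proof}

\subsection{Models with boundary weights}\label{S2b}

Replace the weights on the two axes of $\N^2$ by independent variables, with law $\mu$ on the horizontal axis and law $\nu$ on the vertical axis. Let $B(\bx)$ be the resulting passage time from the origin to $\bx$. For $\bx=(m,n)\geq\bone$ put
\[
  \partial\bx=\{k\be_1:1\leq k\leq m\}\cup\{k\be_2:1\leq k\leq n\}.
\]
For $\bz\in\partial\bx$, let $S(\bz)$ be the sum of the boundary weights between the origin and $\bz$. Let $L(\bz,\bx)$ be the largest weight of a path from $\bz$ to $\bx$ that leaves the axis with its first step. Then
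\begin{equation}\label{eq-exit}
  B(\bx)=\max_{\bz\in\partial\bx}\{S(\bz)+L(\bz,\bx)\}.
\end{equation}
Every maximiser is called an \emph{exit point}. Note that $L(\bz,\bx)\leq G(\bz,\bx)$, and that $L(\bz,\bx)$ depends only on the pairs $(u_\by,v_\by)$ with $\bone\leq\by\leq\bx$. The next lemma is standard, cf.\ \cite{BCS06}.

\begin{lemma}\label{lem-burke}
If $(\mu,\nu)$ is invariant, then the increments of $B$ along any down-right path in $\N^2$ are independent. The horizontal ones have law $\mu$ and the vertical ones have law $\nu$.
\end{lemma}

\begin{proof}
It suffices to consider paths from $(0,n)$ to $(m,0)$. We use induction on the number of unit squares below the path. If there are none, the claim holds by construction. Adding a square replaces two increments $(U,V)$ by \eqref{eq-map}, where $(u,v)$ is independent of all increments on the previous path.
\end{proof}

\subsection{Log-concave functions}

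We shall use the following extension of Busemann's theorem, due to Ball \cite{Bal88}: if $g:\R^2\to[0,\infty)$ is even and log-concave with $0<\int g<\infty$, then
\begin{equation}\label{eq-ball}
  \bz\longmapsto\Big(\int_0^\infty g(t\bz)\,\dd t\Big)^{-1},\quad \bz\neq0,\qquad\text{defines a norm on }\R^2.
\end{equation}

\section{Weight laws with an invariant product measure}\label{S3}

We treat three situations.
\begin{enumerate}
\item Arbitrary weights (Section~\ref{S3a}, Theorem~\ref{thm-structure}). The marginals of $(u,v)$ determine both the continuous invariant pairs and the joint law.
\item Log-concave marginals (Section~\ref{S3b}, Theorem~\ref{thm-logconcave}). Existence is equivalent to the convexity of one explicit function. This yields the family \eqref{eq-F}.
\item Independent weights (Section~\ref{S3c}, Theorem~\ref{thm-indep}). Apart from location and scale, only one parameter remains.
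\end{enumerate}

\subsection{Arbitrary weights}\label{S3a}

No moments or densities are assumed in the first result.

\begin{theorem}\label{thm-structure}
Suppose that a continuous invariant pair exists.
\begin{enumerate}
\item We have $\lambda_1=\lambda_2=:\lambda\in(0,\infty)$, and $\Lambda_i(s)\to\infty$ as $s\uparrow\lambda$ for $i=1,2$.
\item The continuous invariant pairs are exactly the pairs
\begin{equation}\label{eq-tilts}
  \mu_s(\dd x)=\ee^{sx-\Lambda_1(s)}F_1(\dd x),\qquad
  \nu_s(\dd y)=\ee^{(\lambda-s)y-\Lambda_2(\lambda-s)}F_2(\dd y),
\end{equation}
with $0<s<\lambda$. For each of them the law of $R$ has support $\R$.
\item No other law with marginals $F_1,F_2$ has a continuous invariant pair.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(\mu,\nu)$ be a continuous invariant pair, and let $(U,V)\sim\mu\otimes\nu$ be independent of $(u,v)$.

\emph{Step 1: $U$ and $V$ are unbounded above.}
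Suppose that $\operatorname{ess\,sup}U<\infty$. Since $U'\sim U$ and $U'\geq v+U-V$, independence gives $\operatorname{ess\,sup}v\leq\operatorname{ess\,inf}V$. As $V'\sim\nu$ has no atoms, $V'>v$ almost surely. Hence $U'=u$, which is independent of $R=U'-V'$. By invariance, $U$ is independent of $R$. The identities $V=U-R$ and $R=U-V$ now give $|\hat\nu|=|\hat\mu|^2|\hat\nu|$ for the characteristic functions. So $|\hat\mu|=1$ near the origin and $U$ is constant, a contradiction. The argument for $V$ is symmetric. In particular, $R$ is unbounded in both directions.

\emph{Step 2: the tilts.}
On $\{R<-t\}$ we have $U'=u$ unless $v-u>t$. By invariance, for every Borel set $A$,
\[
  \big|\PP(U\in A\mid R<-t)-\PP(u\in A)\big|\leq\PP(v-u>t),
\]
and the right-hand side tends to $0$ as $t\to\infty$. The conditional law on the left has density $x\mapsto\PP(V>x+t)/\PP(R<-t)$ with respect to $\mu$. These densities therefore converge in $L^1(\mu)$ to a density of the law of $u$. By Lemma~\ref{lem-rv} there is $\beta\geq0$ such that
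\begin{equation}\label{eq-tailV}
  F_1(\dd x)\propto\ee^{-\beta x}\mu(\dd x),\qquad
  \lim_{t\to\infty}\frac{\PP(V>t+y)}{\PP(V>t)}=\ee^{-\beta y},\quad y\in\R.
\end{equation}
By symmetry there is $\alpha\geq0$ such that
\begin{equation}\label{eq-tailU}
  F_2(\dd y)\propto\ee^{-\alpha y}\nu(\dd y),\qquad
  \lim_{t\to\infty}\frac{\PP(U>t+x)}{\PP(U>t)}=\ee^{-\alpha x},\quad x\in\R.
\end{equation}

\emph{Step 3: $\mu$ is not the law of $u$, and $\nu$ is not the law of $v$.}
If $U'$ and $u$ had the same law, then $U'\geq u$ would force $U'=u$. Thus $R\leq u-v$ almost surely. This is impossible, because $R$ is unbounded above and independent of $(u,v)$. The second claim is symmetric. In particular $\alpha,\beta>0$.

\emph{Step 4: conclusion.}
By \eqref{eq-tailU}, $\EE\,\ee^{cU}$ is finite for $0\leq c<\alpha$ and infinite for $c>\alpha$. With \eqref{eq-tailV} this gives $\lambda_1=\alpha+\beta$, and likewise $\lambda_2=\alpha+\beta$. Hence $(\mu,\nu)=(\mu_\beta,\nu_\beta)$. By Lemma~\ref{lem-cond}, all pairs \eqref{eq-tilts} are invariant, and they are clearly continuous. If $\Lambda_1(\lambda)$ were finite, the same would be true for $s=\lambda$. But $\nu_\lambda$ is the law of $v$, which contradicts Step~3. So $\Lambda_1(\lambda)=\infty$, and likewise $\Lambda_2(\lambda)=\infty$.

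Let $r\in\R$ and $\varepsilon>0$. Since $\alpha,\beta>0$, both $\mu((t+r,t+r+\varepsilon])$ and $\nu((t,t+\varepsilon])$ are positive for large $t$. Thus $R$ has full support, and (i) and (ii) are proved.

Finally, the marginals determine $\lambda$ and the pair $(\mu_{\lambda/2},\nu_{\lambda/2})$. By \eqref{eq-cond} they determine $F(x,x-r)$ for all $x$ and a dense set of $r$. Right-continuity of $F$ gives (iii).
\end{proof}

\subsection{Log-concave marginals}\label{S3b}

By Theorem~\ref{thm-structure}, two marginals with $\lambda_1=\lambda_2\in(0,\infty)$ leave one candidate for $F$, namely the function defined by \eqref{eq-cond} and \eqref{eq-tilts}. By Lemma~\ref{lem-cond}, the only remaining requirement is that this candidate be a distribution function. This is an inequality rather than a functional equation, which is why there are so many solutions. After multiplying all weights by a constant we may assume that $\lambda=1$.

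\begin{theorem}\label{thm-logconcave}
Let $F_1,F_2$ have log-concave densities $f_1,f_2$, with $\lambda_1=\lambda_2=1$. Let $g_i(t)=t^{-1}f_i(-\log t)$, so that $g_1,g_2$ are the densities of $\ee^{-u},\ee^{-v}$. There is a law with marginals $F_1,F_2$ that has a continuous invariant pair if and only if
\begin{equation}\label{eq-ell}
  \ell(\sigma,\tau)=\Big(\int_0^\infty g_1(\sigma t)\,g_2(\tau t)\,\dd t\Big)^{-1}
\end{equation}
is convex on $(0,\infty)^2$. Its distribution function is then \eqref{eq-F}.
\end{theorem}

\begin{proof}
Put $a_i(x)=\ee^xf_i(x)=g_i(\ee^{-x})$. Since $\lambda_i=1$, the concave function $\log a_i$ is finite on a right half-line, and its slope decreases to $0$. Hence $a_i$ is non-decreasing and grows more slowly than any exponential. Moreover, for $x<x'$ the ratio $a_i(x+t)/a_i(x'+t)$ is non-decreasing in $t$ where it is defined, and it tends to $1$ as $t\to\infty$. The function
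\[
  H(x,y)=\int_\R\ee^{-t}a_1(x+t)\,a_2(y+t)\,\dd t=\frac1{\ell(\ee^{-x},\ee^{-y})}
\]
is positive, finite and continuous. In this proof $F$ denotes the function \eqref{eq-F}. It is continuous, and a change of variables shows that
\begin{equation}\label{eq-diag}
  F(x+z,y+z)=\frac1{H(x,y)}\int_{-\infty}^z\ee^{-t}a_1(x+t)\,a_2(y+t)\,\dd t,\qquad z\in\R.
\end{equation}

\emph{Step 1: reduction to an inequality.}
Under $\mu_s\otimes\nu_s$ the variable $R$ has a positive density. Given $R=r$, the density of $U$ is proportional to $\ee^{-x}a_1(x)a_2(x-r)$. So $F$ satisfies \eqref{eq-cond}. By Theorem~\ref{thm-structure} and Lemma~\ref{lem-cond}, the required law exists if and only if $F$ is a distribution function with marginals $F_1,F_2$.

Since $a_2$ is non-decreasing, $0\leq F(x,y)\leq F_1(x)$. Dividing numerator and denominator in \eqref{eq-diag} by $a_2(y)$ and using dominated convergence, we get $F(x,y)\to F_1(x)$ as $y\to\infty$. The same holds with the coordinates exchanged. It remains to decide when $F$ has non-negative increments over all rectangles.

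\emph{Step 2: the rectangle increments.}
Fix $x_0<x_1$ and $y_0<y_1$, and write $H_{ij}=H(x_i,y_j)$. Let $\Delta(z)$ be the increment of $F$ over $(x_0+z,x_1+z]\times(y_0+z,y_1+z]$. On the half-line, or line, where $a_1(x_1+t)a_2(y_1+t)>0$, put
\[
  \omega(\dd t)=\ee^{-t}a_1(x_1+t)\,a_2(y_1+t)\,\dd t,\qquad
  \xi(t)=\frac{a_1(x_0+t)}{a_1(x_1+t)},\qquad
  \eta(t)=\frac{a_2(y_0+t)}{a_2(y_1+t)}.
\]
By \eqref{eq-diag},
\[
  \Delta(z)=\int_{-\infty}^z\Psi(\xi(t),\eta(t))\,\omega(\dd t),\qquad
  \Psi(\xi,\eta)=\frac1{H_{11}}-\frac\xi{H_{01}}-\frac\eta{H_{10}}+\frac{\xi\eta}{H_{00}},
\]
and $\Delta(\pm\infty)=0$. The numbers $H_{11},H_{01},H_{10},H_{00}$ are the $\omega$-integrals of $1,\xi,\eta,\xi\eta$. As $\xi$ and $\eta$ are non-decreasing, Chebyshev's association inequality gives $H_{00}H_{11}\geq H_{01}H_{10}$. Therefore
\begin{equation}\label{eq-Psi}
  H_{00}\Psi(\xi,\eta)=\Big(\xi-\frac{H_{00}}{H_{10}}\Big)\Big(\eta-\frac{H_{00}}{H_{01}}\Big)-c,
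  \qquad c=\frac{H_{00}^2}{H_{01}H_{10}}-\frac{H_{00}}{H_{11}}\geq0.
\end{equation}

We claim that $\Delta\geq0$ on $\R$ if and only if $\Psi(1,1)\leq0$. If $\Psi(1,1)>0$, the integrand is positive for large $t$. Since $\Delta(\infty)=0$, it follows that $\Delta(z)<0$ for large $z$.

Now let $\Psi(1,1)\leq0$, and suppose that the integrand is positive at $t$. The two brackets in \eqref{eq-Psi} then have the same sign at $t$. They cannot both be positive, since $\xi(t),\eta(t)\leq1$ would give $\Psi(1,1)>0$. So both are negative, and by monotonicity the integrand is positive at all earlier times as well. Thus $\Delta$ is first non-decreasing and then non-increasing. As it vanishes at $\pm\infty$, it is non-negative. This proves the claim.

Finally, $\Psi(1,1)$ is the increment of $1/H$ over $(x_0,x_1]\times(y_0,y_1]$. Hence $F$ is a distribution function if and only if all rectangle increments of $\ell$ are non-positive. Since $\ell$ is homogeneous of degree one, Lemma~\ref{lem-submod} shows that this is equivalent to convexity.
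\end{proof}

\begin{corollary}\label{cor-family}
Let $g_1,g_2$ be non-increasing log-concave probability densities on $(0,\infty)$. Then \eqref{eq-F} is the distribution function of a vector $(u,v)$ such that $\ee^{-u}$ and $\ee^{-v}$ have densities $g_1$ and $g_2$. For this law $\lambda=1$, and all pairs \eqref{eq-tilts} are invariant.
\end{corollary}

\begin{proof}
The function $\log g_i$ is concave and non-increasing, and $x\mapsto\ee^{-x}$ is convex. So $f_i(x)=\ee^{-x}g_i(\ee^{-x})$ is log-concave. From $0<g_i(0+)<\infty$ we get $\lambda_i=1$. The function $g(\sigma,\tau)=g_1(|\sigma|)g_2(|\tau|)$ is even and log-concave, so $\ell$ is convex by \eqref{eq-ball}.
\end{proof}

\begin{example}[Maxima of exponential variables]\label{ex-max}
Let $g_1(t)=g_2(t)=k(1-t)^{k-1}$ on $(0,1)$, where $k\geq1$ is an integer. Each of $u$ and $v$ is then distributed as the maximum of $k$ independent standard exponential variables. For $k=1$ we obtain $F(x,y)=1-\ee^{-\min\{x,y\}}$ for $x,y\geq0$, that is, $u=v$. For $k=2$ we obtain the symmetric law with
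\[
  F(x,y)=(1-\ee^{-x})^2\Big(1-\frac{2}{3\ee^{y}-\ee^{x}}\Big),\qquad 0\leq x\leq y.
\]
\end{example}

\begin{example}[One exponential marginal]\label{ex-exp}
Let $g_1$ be the uniform density on $(0,1)$, and let $g_2$ be any non-increasing log-concave density. Then $u$ is standard exponential, and
\[
  F(x,y)=1-\frac{\PP(v>y)}{\PP(v>y-x)},\qquad x\geq0,\ y\in\R.
\]
\end{example}

\begin{remark}
The condition in Theorem~\ref{thm-logconcave} can fail. If $g_1(0+)=\infty$, then $\ell(\sigma,1)\to0$ as $\sigma\downarrow0$. On the other hand $\ell(\sigma,1)/\sigma\to\infty$, because $g_1$ grows more slowly than any power at the origin. So $\ell$ is not convex. For instance, gamma marginals with shape parameter greater than one have no coupling with a continuous invariant pair.
\end{remark}

\subsection{Independent weights}\label{S3c}

For $\kappa\in\R$ consider the distribution functions
\[
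  \Phi_\kappa(x)=\big(\max\{1+\kappa\ee^{-x},0\}\big)^{-1/\kappa}\quad(\kappa\neq0),\qquad
  \Phi_0(x)=\exp(-\ee^{-x}).
\]
They satisfy $\Phi_\kappa(x)=(\ee^x+\kappa)\Phi_\kappa'(x)$ almost everywhere.

\begin{theorem}\label{thm-indep}
Let $u$ and $v$ be independent with densities $f_1$ and $f_2$. A continuous invariant pair exists if and only if there are $\lambda>0$ and $b_1,b_2,\kappa\in\R$ such that
\[
  F_1(x)=\Phi_\kappa(\lambda x+b_1),\qquad F_2(y)=\Phi_{-\kappa}(\lambda y+b_2).
\]
In particular, among i.i.d.\ edge weights with a density only Gumbel weights have a continuous invariant pair.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm-structure} and scaling, we may assume in both directions that $\lambda_1=\lambda_2=1$. Fix $s\in(0,1)$, and let $h$ be the density of $R$ under $\mu_s\otimes\nu_s$. Comparing the densities of $(U,V)$ and $(U',V')$, we see that invariance is equivalent to
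\begin{equation}\label{eq-indep}
  C\ee^{sx+(1-s)y}f_1(x)f_2(y)=h(x-y)\big(f_1(x)F_2(y)+F_1(x)f_2(y)\big)\quad\text{a.e.},
\end{equation}
where $C$ is the normalising constant. For the laws in the statement, the last bracket equals $f_1(x)f_2(y)(\ee^{x+b_1}+\ee^{y+b_2})$. The two sides of \eqref{eq-indep} then differ by a factor that depends only on $x-y$. This factor is $1$, since both sides give the same law to $x-y$.

Conversely, assume \eqref{eq-indep}. Integration over $y$ shows that the density of $U$ is at least $F_1$ times the density of $U+(v-V)$. The laws of $v$ and $V$ are equivalent, so by Steinhaus' theorem the density of $v-V$ is positive on some interval $(-\varepsilon,\varepsilon)$. Hence $f_1>0$ at almost every point of $\{F_1>0\}$ within distance $\varepsilon$ of the support of $u$. By iteration, $f_1>0$ almost everywhere on $\{F_1>0\}$. The same holds for $f_2$.

Put $\phi_i=F_i/f_i$ on $\{F_i>0\}$. By \eqref{eq-indep}, $\ee^{-x}(\phi_1(x)+\phi_2(y))$ is almost everywhere a function of $x-y$. So for each $t>0$ there is a constant $c(t)$ with
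\[
  \phi_1(x+t)=\ee^t\phi_1(x)+c(t),\qquad \phi_2(y+t)=\ee^t\phi_2(y)-c(t)\quad\text{a.e.}
\]
Applying two shifts in either order gives $c(t)(\ee^{t'}-1)=c(t')(\ee^t-1)$, whence $c(t)=\kappa(1-\ee^t)$ for some $\kappa$. Therefore $\phi_1(x)=c_1\ee^x+\kappa$ and $\phi_2(y)=c_2\ee^y-\kappa$ almost everywhere. Since $1/\phi_i=(\log F_i)'$ is positive and integrable at $+\infty$, we have $c_1,c_2>0$. Integration completes the proof.
\end{proof}

\begin{remark}
The models of Theorem~\ref{thm-indep} are known polymers in another form. For $\kappa=0$, max-stability shows that $\ee^{G}$ obeys, in law, the recursion of the log-gamma polymer \cite{Sep12} with parameter $1$. This observation is not ours; the same use of Gumbel weights appears in \cite{BD04}. For $\kappa>0$, $\lambda=1$ and $b_1=b_2=0$, the variable $\exp\max\{u,v+r\}$ has the law of $\kappa(W-1)+\kappa W\ee^r$, where $1/W$ has the beta law with parameters $1$ and $1/\kappa$. This is the recursion of an inverse-beta polymer \cite{TLD15}.
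\end{remark}

\section{Limit shapes and fluctuations}\label{S4}

For the exponential corner growth model, Bal\'azs, Cator and Sepp\"al\"ainen \cite{BCS06} derived the fluctuation exponent $1/3$ from the Burke property. Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS20,EJS23} obtained tail bounds of optimal order from an identity of Rains \cite{Rai00}, and their method was developed further in \cite{EGO22,LS23}. Infinite-dimensional classes with this exponent are known for deposition processes \cite{BKS12} and for interacting diffusions \cite{LNS23}. We are not aware of an earlier infinite-dimensional class of last-passage models with explicit shapes and two-sided variance bounds.

For $\varepsilon>0$ let $\cC_\varepsilon=\{(m,n)\in(0,\infty)^2:\min\{m,n\}\geq\varepsilon(m+n)\}$.

\begin{theorem}\label{thm-kpz}
Suppose that a continuous invariant pair exists, and that $\EE\,\ee^{-s_0u}$ and $\EE\,\ee^{-s_0v}$ are finite for some $s_0>0$. For $\bx=(m,n)\in(0,\infty)^2$ put
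\begin{equation}\label{eq-gamma}
  M_\bx(s)=m\Lambda_1'(s)+n\Lambda_2'(\lambda-s),\qquad \gamma(\bx)=\min_{0<s<\lambda}M_\bx(s).
\end{equation}
\begin{enumerate}
\item For each $\bx\in(0,\infty)^2$ we have $G(\lfloor k\bx\rfloor)/k\to\gamma(\bx)$ almost surely as $k\to\infty$. The function $\gamma$ is real analytic, and $\partial^2\gamma/\partial n^2<0$.
\item For each $\varepsilon>0$ there are $c,C>0$ such that, for $\bx\in\cC_\varepsilon\cap\Z^2$, $N=|\bx|$ and $t>0$,
\[
  \PP\big(|G(\bx)-\gamma(\bx)|>t\big)\leq C\exp\big(-c\min\{t^{3/2}N^{-1/2},\,t\}\big).
\]
\item For each $\varepsilon>0$ there are $c,C>0$ such that, for $\bx\in\cC_\varepsilon\cap\Z^2$ with $N=|\bx|\geq C$,
\[
  cN^{2/3}\leq\Var G(\bx)\leq CN^{2/3}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Log-concave densities have exponential tails. So Theorem~\ref{thm-kpz} applies to every model in Theorem~\ref{thm-logconcave} and Corollary~\ref{cor-family}.
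\end{remark}

\subsection{Proof of Theorem \ref{thm-kpz}}\label{S4a}

Two points differ from the classical models. First, the curvature of $\gamma$ cannot be read off from a formula; we derive it from invariance in Lemma~\ref{lem-curv}. Second, the usual passage from $B$ to $G$ rotates the lattice by the angle $\pi$. Our models are not invariant under this rotation, since it turns the two edges entering a vertex into two edges leaving it. We use a recursion over scales instead.

\begin{lemma}\label{lem-curv}
The function $\chi(s)=\Lambda_1''(s)/\Lambda_2''(\lambda-s)$ satisfies $\chi'>0$, and it maps $(0,\lambda)$ onto $(0,\infty)$.
\end{lemma}

\begin{proof}
Let $(U,V)\sim\mu_s\otimes\nu_s$. The variances are $\sigma_1^2=\Lambda_1''(s)$ and $\sigma_2^2=\Lambda_2''(\lambda-s)$. Put
\[
  W=\frac{U-\EE U}{\sigma_1^2}+\frac{V-\EE V}{\sigma_2^2}.
\]
By independence, $\EE W=\EE[WR]=0$ and
\[
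  \EE[WR^2]=\frac{\Lambda_1'''(s)}{\Lambda_1''(s)}+\frac{\Lambda_2'''(\lambda-s)}{\Lambda_2''(\lambda-s)}=(\log\chi)'(s).
\]
By invariance, $\EE[W\mid R]=\varphi(R)$, where
\[
  \varphi(r)=\sigma_1^{-2}\,\EE\max\{u,v+r\}+\sigma_2^{-2}\,\EE\max\{u-r,v\}+\text{const}.
\]
The function $\varphi$ is convex and tends to $+\infty$ as $r\to\pm\infty$. Since $\EE\varphi(R)=0$ and $R$ has full support, $\varphi$ takes negative values. So it has exactly two zeros $r_1<r_2$, and it is negative precisely between them. Hence
\[
  (\log\chi)'(s)=\EE\big[\varphi(R)(R-r_1)(R-r_2)\big]>0.
\]
By Theorem~\ref{thm-structure}~(i), $\Lambda_1''$ is unbounded near $\lambda$, whereas $\Lambda_2''(0+)=\Var v<\infty$. Thus $\chi(\lambda-)=\infty$, and by symmetry $\chi(0+)=0$.
\end{proof}

We have $M_\bx'(s)=\Lambda_2''(\lambda-s)(m\chi(s)-n)$. So $M_\bx$ has the unique minimiser $\zeta(\bx)=\chi^{-1}(n/m)$, and $M_\bx''(\zeta(\bx))>0$. It follows that $\gamma$ is real analytic, with
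\[
  \nabla\gamma(\bx)=\big(\Lambda_1'(\zeta(\bx)),\,\Lambda_2'(\lambda-\zeta(\bx))\big).
\]
Since $\partial\zeta/\partial n>0$, we get $\partial^2\gamma/\partial n^2<0$.

From now on $c,C,c_1,C_1,\dots$ are positive constants that depend only on the weight law and on $\varepsilon$. The values of $c$ and $C$ may change from line to line. On $\cC_\varepsilon$ the function $\zeta$ stays in a compact subinterval of $(0,\lambda)$, and it is a Lipschitz function of $\hat\bx$. Choose $\delta_0\in(0,1)$ so that the closed $3\delta_0$-neighbourhood of this subinterval lies in $(0,\lambda)$, and so that
\begin{equation}\label{eq-M2}
  c|\bx|\leq M_\bx''(s)\leq C|\bx|\qquad\text{for }\bx\in\cC_\varepsilon,\ |s-\zeta(\bx)|\leq3\delta_0.
\end{equation}
As $\nabla\gamma(\bq)\cdot\by=M_\by(\zeta(\bq))$, Taylor's formula also gives
\begin{equation}\label{eq-taylor}
  0\leq\nabla\gamma(\bq)\cdot\by-\gamma(\by)\leq C|\by|\,|\hat\by-\hat\bq|^2,\qquad\by,\bq\in\cC_\varepsilon.
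\end{equation}

Let $B^{s,t}$ be the model of Section~\ref{S2b} with boundary laws $\mu_s$ and $\nu_t$. Splitting \eqref{eq-exit} according to the two axes, we write $B^{s,t}=\max\{B_1^s,B_2^t\}$. We couple the boundary weights for all parameters by their quantile functions. The horizontal weights are then non-decreasing in $s$, and the vertical weights are non-increasing in $t$. The next two lemmas follow the arguments of \cite{EJS20,EJS23}.

\begin{lemma}\label{lem-mgf}
For $s,t\in(0,\lambda)$ and lattice points $\bx\geq\bone$,
\begin{equation}\label{eq-mgf}
  \EE\exp\big((t-s)B^{s,t}(\bx)\big)=\exp\int_s^tM_\bx(r)\,\dd r.
\end{equation}
Moreover, for $\bx\in\cC_\varepsilon\cap\Z^2$ and $0<\delta\leq\delta_0$,
\begin{equation}\label{eq-upper}
  \EE\exp\big(2\delta(G(\bx)-\gamma(\bx))\big)\leq\exp\big(C|\bx|\delta^3\big),\qquad \EE G(\bx)\leq\gamma(\bx).
\end{equation}
\end{lemma}

\begin{proof}
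Change the law of the first $m$ horizontal boundary weights from $\mu_s$ to $\mu_t$. The left-hand side of \eqref{eq-mgf} becomes
\[
  \ee^{m(\Lambda_1(t)-\Lambda_1(s))}\,\EE\exp\big((t-s)(B^{t,t}(m,n)-B^{t,t}(m,0))\big).
\]
By Lemma~\ref{lem-burke}, the last difference is a sum of $n$ independent variables with law $\nu_t$. The expectation therefore equals $\exp(n\Lambda_2(\lambda-s)-n\Lambda_2(\lambda-t))$, and \eqref{eq-mgf} follows.

Next, $B^{s,t}(\bx+\bone)\geq B^{s,t}(\bone)+G(\bone,\bx+\bone)$, and the two summands are independent. For $s<t$, two applications of \eqref{eq-mgf} give $\EE\,\ee^{(t-s)G(\bx)}\leq\exp\int_s^tM_\bx$. Take $s=\zeta(\bx)-\delta$ and $t=\zeta(\bx)+\delta$, and use \eqref{eq-M2}. The bound on $\EE G(\bx)$ follows from Jensen's inequality as $\delta\downarrow0$.
\end{proof}

\begin{lemma}\label{lem-exit}
Let $\bx\in\cC_\varepsilon\cap\Z^2$, $0<\delta\leq\delta_0$ and $s,t\in[\zeta(\bx)-\delta,\zeta(\bx)+\delta]$. For every integer $w\geq C_1|\bx|\delta$,
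\[
  \PP\big(B^{s,t}(\bx)\text{ has an exit point }\bz\text{ with }|\bz|>w\big)\leq2\ee^{-c_1w\delta^2}.
\]
\end{lemma}

\begin{proof}
By symmetry it suffices to treat exit points $k\be_1$ with $k>w$, and we may assume that $w<m$. The existence of such an exit point is preserved when the horizontal boundary weights are raised or the vertical ones are lowered. So we may replace both parameters by $\max\{s,t\}$, which we again call $s$.

By Lemma~\ref{lem-burke}, the increments of $B^{s,s}$ along $\{w\}\times\N$ are independent with law $\nu_s$. They are also independent of all weights to the right of this line. Hence $B^{s,s}(w\be_1+\cdot)-B^{s,s}(w\be_1)$ is a copy of the model $B^{s,s}$. On the event in question, an optimal path of this copy to $\by=\bx-w\be_1$ starts horizontally. The probability is therefore at most
\[
  \PP\big(B_1^s(\by)\geq B_2^s(\by)\big)\leq\PP\big(B^{s+\delta,s}(\by)=B^{s+\delta,s+2\delta}(\by)\big),
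\]
since on the first event both variables in the second equal $B_1^{s+\delta}(\by)$. By the Cauchy--Schwarz inequality and \eqref{eq-mgf}, this is at most
\[
  \EE\exp\Big(\frac\delta2B^{s+\delta,s+2\delta}(\by)-\frac\delta2B^{s+\delta,s}(\by)\Big)
  \leq\exp\Big(\frac12\int_s^{s+\delta}\big(M_\by(r+\delta)-M_\by(r)\big)\,\dd r\Big).
\]
On $[s,s+2\delta]$ we have $M_\by'=M_\bx'-w\Lambda_1''\leq C|\bx|\delta-cw$. This is at most $-cw/2$ if $C_1$ is large enough.
\end{proof}

The following consequence no longer involves boundary weights.

\begin{lemma}\label{lem-step}
Let $\bq\in\cC_\varepsilon\cap\Z^2$ and $|\bq|^{-1}\leq\delta\leq\delta_0$. With probability at least $1-C\exp(-c|\bq|\delta^3)$ there is $\bz\in\partial\bq$ such that
\[
  |\bz|\leq C|\bq|\delta\qquad\text{and}\qquad
  L(\bz,\bq)\geq\nabla\gamma(\bq)\cdot(\bq-\bz)-C|\bq|\delta^2.
\]
\end{lemma}

\begin{proof}
Put $\zeta=\zeta(\bq)$, $B=B^{\zeta+\delta,\zeta-\delta}(\bq)$ and $w=\lceil C_1|\bq|\delta\rceil$. By \eqref{eq-mgf} and $M_\bq\geq\gamma(\bq)$, we have $\EE\,\ee^{-2\delta B}\leq\ee^{-2\delta\gamma(\bq)}$. So $B\geq\gamma(\bq)-|\bq|\delta^2$ outside an event of probability $\exp(-2|\bq|\delta^3)$. By Lemma~\ref{lem-exit}, all exit points satisfy $|\bz|\leq w$ outside an event of probability $2\exp(-c|\bq|\delta^3)$.

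The sequence $\exp\{\delta S(k\be_1)-k(\Lambda_1(\zeta+2\delta)-\Lambda_1(\zeta+\delta))\}$ is a positive martingale with mean one. By the maximal inequality, outside an event of probability $\exp(-|\bq|\delta^3)$,
\[
  S(k\be_1)\leq k\Lambda_1'(\zeta)+Ck\delta+|\bq|\delta^2\qquad\text{for all }k.
\]
The vertical axis is treated in the same way. On the intersection of these events, every exit point satisfies $S(\bz)\leq\nabla\gamma(\bq)\cdot\bz+C|\bq|\delta^2$. The claim follows from $L(\bz,\bq)=B-S(\bz)$ and $\gamma(\bq)=\nabla\gamma(\bq)\cdot\bq$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-kpz}]
We use the preceding estimates for the cone $\cC_{\varepsilon/4}$. Let $\bx\in\cC_\varepsilon\cap\Z^2$ and $N=|\bx|$.

\medskip\noindent
\emph{The upper tail in \textup{(ii)}.}
Apply Markov's inequality to \eqref{eq-upper} with $\delta=\min\{\delta_0,(t/CN)^{1/2}\}$. This gives $\PP(G(\bx)-\gamma(\bx)>t)\leq\ee^{-\delta t}$.

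\medskip\noindent
\emph{The lower tail in \textup{(ii)}.}
Bounding $G$ from below by the weight of one fixed path, we get
\begin{equation}\label{eq-onepath}
  \PP\big(G(\by)<\gamma(\by)-t\big)\leq\ee^{C|\by|-s_0t},\qquad\by\in\cC_{\varepsilon/4}\cap\Z^2.
\end{equation}
We shall show that, for a sufficiently small constant $\delta_1\leq\delta_0$,
\begin{equation}\label{eq-lower}
  \PP\big(G(\bx)<\gamma(\bx)-C_2N\delta^2\big)\leq C\ee^{-cN\delta^3},\qquad0<\delta\leq\delta_1.
\end{equation}
This gives the assertion for $t\leq C_2\delta_1^2N$. By monotonicity it then holds for $t$ up to any fixed multiple of $N$, and \eqref{eq-onepath} covers all larger $t$.

To prove \eqref{eq-lower} we may assume that $N\delta^3\geq1$. We construct random lattice points $\bx=\bx_0\geq\bx_1\geq\cdots$. Put $N_j=|\bx_j|$ and $d_j=\delta(N/N_j)^{2/5}$, so that
\begin{equation}\label{eq-scales}
  N_jd_j^2=N\delta^2(N_j/N)^{1/5},\qquad N_jd_j^3=N\delta^3(N/N_j)^{1/5}\geq1.
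\end{equation}
If $d_j>\delta_1$, we stop and set $J=j$. Otherwise $N_j\geq\delta_1^{-3}$. We then apply Lemma~\ref{lem-step}, with $\bq=\lfloor\bx_j/2\rfloor$ and with $d_j$ in place of $\delta$, to the quadrant with corner $\bx_j-\bq$. If there is no point $\bz$ as in that lemma, the construction fails. Otherwise we choose $\bz$ by a fixed rule and put $\bx_{j+1}=\bx_j-\bq+\bz$.

A successful step satisfies $|\bx_{j+1}-\bx_j/2|\leq CN_jd_j$. For small $\delta_1$ this gives
\[
  \tfrac12N_j\leq N_{j+1}\leq\tfrac34N_j,\qquad
  |\hat\bx_{j+1}-\hat\bx_j|+|\hat\bq-\hat\bx_j|\leq Cd_j.
\]
The $d_j$ thus grow geometrically, and the total change of direction is at most $C\delta_1$. By induction, for small $\delta_1$ all points $\bx_j$ lie in $\cC_{\varepsilon/2}$ and all points $\bq$ lie in $\cC_{\varepsilon/4}$. So Lemma~\ref{lem-step} is applicable at every step. Together with \eqref{eq-taylor}, it shows that a successful step yields
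\begin{equation}\label{eq-gain}
  G(\bx_{j+1},\bx_j)\geq\gamma(\bx_j)-\gamma(\bx_{j+1})-CN_jd_j^2.
\end{equation}

Step $j$ inspects only weights at vertices that exceed $\bx_j-\bq$ in both coordinates. None of these vertices is $\leq\bx_{j+1}$. Conditionally on the steps made so far, the weights at the vertices $\leq\bx_{j+1}$ therefore have their original law. By Lemma~\ref{lem-step} and \eqref{eq-scales}, the construction fails with probability at most
\[
  \sum_{j\geq0}C\exp\big(-cN\delta^3(4/3)^{j/5}\big)\leq C\ee^{-cN\delta^3}.
\]
If it does not fail, then summing \eqref{eq-gain} and using \eqref{eq-scales} gives
\[
  G(\bx)-\gamma(\bx)\geq G(\bx_J)-\gamma(\bx_J)-CN\delta^2.
\]
Moreover $N_J\leq\delta_1^{-2}N_Jd_J^2\leq\delta_1^{-2}N\delta^2$. Applying \eqref{eq-onepath} conditionally, we find that $G(\bx_J)-\gamma(\bx_J)\geq-CN\delta^2$ outside an event of probability $\ee^{-N\delta^2}$. This proves \eqref{eq-lower}, and hence (ii).

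The convergence in (i) now follows from the Borel--Cantelli lemma. Integration of (ii) gives $\EE(G(\bx)-\gamma(\bx))^2\leq CN^{2/3}$, which implies the upper bound in (iii).

\medskip\noindent
\emph{The lower bound in \textup{(iii)}.}
Let $\theta\in(0,\frac12)$ and $K\geq1$ be parameters. Until they are fixed, all constants are independent of them, and $N$ is assumed to be large in terms of $\theta$ and $K$. Put
\[
  \bq=\lfloor\theta\bx\rfloor,\qquad\zeta=\zeta(\bq),\qquad\delta=K|\bq|^{-1/3}.
\]
In the quadrant with corner $\bx-\bq$ consider $B=B^{\zeta-\delta,\zeta+\delta}(\bq)$. We have
\[
  B\leq\max\{B^{\zeta-\delta,\zeta+3\delta}(\bq),\,B^{\zeta-3\delta,\zeta+\delta}(\bq)\}.
\]
Hence \eqref{eq-mgf} and \eqref{eq-M2} give
\[
  \EE\,\ee^{2\delta(B-\gamma(\bq))}\geq\ee^{cK^3},\qquad
  \EE\,\ee^{4\delta(B-\gamma(\bq))}\leq2\ee^{CK^3}.
\]
Let $w=\lceil C_3|\bq|\delta\rceil$ with $C_3$ large. By Lemma~\ref{lem-exit} and the Cauchy--Schwarz inequality, the event that some exit point has $|\bz|>w$ contributes at most $2$ to the first expectation. Outside this event $B-\gamma(\bq)\leq S^*+L^*$, where
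\[
  S^*=\max_{\bz}\{S(\bz)-\nabla\gamma(\bq)\cdot\bz\},\qquad
  L^*=\max_{\bz}\{L(\bz,\bq)-\nabla\gamma(\bq)\cdot(\bq-\bz)\},
\]
and both maxima are over $\bz\in\partial\bq$ with $|\bz|\leq w$.

By Taylor's formula, the two random walks in $S^*$ satisfy the assumptions of Lemma~\ref{lem-walk}. For instance, the logarithm of the first exponential moment on the horizontal axis is $\Lambda_1(\zeta+\delta)-\Lambda_1(\zeta-\delta)-2\delta\Lambda_1'(\zeta)=O(\delta^3)$. Also $w\delta^3\leq1$ for large $N$. Thus $\EE\,\ee^{2\delta S^*}\leq CK^3$. Since $S^*$ and $L^*$ are independent,
\begin{equation}\label{eq-Lstar}
  \EE\,\ee^{2\delta L^*}\geq\frac{\ee^{cK^3}-2}{CK^3}.
\end{equation}

Let $\bz^*$ attain $L^*$, and put $\by=\bx-\bq+\bz^*$. Then $|\hat\by-\hat\bq|\leq C(w/N+1/|\bq|)\leq C\theta\delta$. From $G(\bx)\geq G(\by)+L(\bz^*,\bq)$ and \eqref{eq-taylor} we get
\[
  G(\bx)-\gamma(\bx)\geq L^*+G(\by)-\gamma(\by)-CN\theta^2\delta^2.
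\]
As before, the weights that determine $L^*$ and $\bz^*$ do not enter $G(\by)$. Given these weights, $G(\by)-\gamma(\by)$ has mean at least $-CN^{1/3}$, by (ii) for the cone $\cC_{\varepsilon/2}$. The conditional Jensen inequality and \eqref{eq-Lstar} yield
\[
  \EE\,\ee^{2\delta(G(\bx)-\gamma(\bx))}\geq\frac{\ee^{cK^3}-2}{CK^3}\,\exp\big(-C\theta K^3-CK\theta^{-1/3}\big).
\]
Fix $\theta$ with $C\theta\leq c/2$. Then fix $K$ so large that the right-hand side is at least $4$.

Now $N\delta^3$ is bounded, so $\EE\,\ee^{4\delta(G(\bx)-\gamma(\bx))}\leq C$ by \eqref{eq-upper}. By the Paley--Zygmund inequality, $\ee^{2\delta(G(\bx)-\gamma(\bx))}\geq2$ with probability at least $c$. In other words,
\[
  \PP\big(G(\bx)\geq\gamma(\bx)+cN^{1/3}\big)\geq c.
\]
Since $\EE G(\bx)\leq\gamma(\bx)$ by \eqref{eq-upper}, it follows that $\Var G(\bx)\geq cN^{2/3}$.
\end{proof}

\subsection{Discussion}\label{S4b}

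Formula \eqref{eq-gamma} involves only the marginal laws of the weights, so it is easy to evaluate.

\begin{example}
In Example~\ref{ex-max} we have $\Lambda_1'(s)=\Lambda_2'(s)=\sum_{j=1}^k(j-s)^{-1}$. Therefore
\[
  \gamma(m,n)=\min_{0<s<1}\sum_{j=1}^k\Big(\frac m{j-s}+\frac n{j-1+s}\Big),\qquad
  \gamma(1,1)=\sum_{j=1}^k\frac4{2j-1}.
\]
For $k=1$ this is Rost's formula $\gamma(m,n)=(\sqrt m+\sqrt n)^2$, see \cite{Ros81}. For $k=2$ it gives $G(N,N)/N\to16/3$.
\end{example}

The next corollary shows that the new models are not reparametrisations of one another.

\begin{corollary}
In Example~\ref{ex-exp}, different densities $g_2$ give different limit shapes.
\end{corollary}

\begin{proof}
The range of $\nabla\gamma$ is the curve $\{((1-s)^{-1},\Lambda_2'(1-s)):0<s<1\}$. It determines $\Lambda_2$ on $(0,1)$, and hence the law of $v$.
\end{proof}

Several questions remain. We have not classified the invariant pairs with atoms, which include those of the geometric and Bernoulli models. For marginals that are not log-concave, Theorem~\ref{thm-structure} identifies the only candidate for $F$, but we have no criterion as simple as \eqref{eq-ell} for it to be a distribution function. We expect the fluctuations in Theorem~\ref{thm-kpz} to have a Tracy--Widom limit, but we do not prove this. Finally, our results concern the particular couplings described in Section~\ref{S3}. They say nothing about the fluctuations for general i.i.d.\ vertex or edge weights.

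\section{Auxiliary results}\label{S5}

The first lemma is a variant of the characterisation theorem for regularly varying functions, cf.\ \cite[Sections~1.4 and~1.10]{BGT87}.

\begin{lemma}\label{lem-rv}
Let $\mu$ be a probability law without atoms, let $T:\R\to(0,\infty)$ be non-increasing, and let $c(t)>0$. Suppose that $T(\cdot+t)/c(t)\to\rho$ in $L^1(\mu)$ as $t\to\infty$, where $\rho\neq0$. Then there is $\beta\geq0$ such that $T(t+y)/T(t)\to\ee^{-\beta y}$ for every $y\in\R$, and $\rho(x)$ is $\mu$-almost everywhere a constant multiple of $\ee^{-\beta x}$.
\end{lemma}

\begin{proof}
Compose all functions with the quantile function of $\mu$, which is strictly increasing. We obtain non-increasing functions on $(0,1)$ that converge in $L^1$. They therefore converge at every continuity point of the monotone version of the limit. So there is an uncountable set $D\subset\R$ on which $T(x+t)/c(t)$ has a positive finite limit.

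The set of $y$ for which $T(t+y)/T(t)$ has a positive finite limit is an additive group. It contains $D-D$, so it is dense. On this group the limit is multiplicative and non-increasing, hence equal to $\ee^{-\beta y}$ for some $\beta\geq0$. By monotonicity the convergence extends to all $y$. Comparing $T(x+t)$ with $T(x_0+t)$ for one $x_0\in D$ gives the form of $\rho$.
\end{proof}

\begin{lemma}\label{lem-submod}
Let $\ell:(0,\infty)^2\to\R$ be continuous and homogeneous of degree one. Then $\ell$ is convex if and only if its increments over all rectangles are non-positive.
\end{lemma}

\begin{proof}
Write $\ell(\sigma,\tau)=\tau j(\sigma/\tau)$. Then $\ell$ is convex if and only if $j$ is convex. For smooth $j$ the claim follows from $\partial_\sigma\partial_\tau\ell=-\sigma\tau^{-2}j''(\sigma/\tau)$. In general, replace $\ell$ by $\int\ell(\sigma\ee^r,\tau)\psi(r)\,\dd r$, where $\psi$ is a mollifier. Both properties are preserved by this operation and by pointwise limits.
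\end{proof}

\begin{lemma}\label{lem-walk}
Let $(S_k)_{k\geq0}$ be a random walk with $S_0=0$, and let $0<\delta\leq1$. Suppose that $|\log\EE\,\ee^{2\delta S_1}|\leq A\delta^3$ and $\log\EE\,\ee^{4\delta S_1}\leq A\delta^2$. If $w\delta^3\leq1$, then
\[
  \EE\max_{k\leq w}\ee^{2\delta S_k}\leq2\ee^{4A}(1+w\delta^2).
\]
\end{lemma}

\begin{proof}
The sequence $Y_k=\ee^{2\delta S_k}/\EE\,\ee^{2\delta S_k}$ is a martingale, and $\ee^{2\delta S_k}\leq\ee^AY_k$ for $k\leq w$. Put $b=\lceil\delta^{-2}\rceil\leq2\delta^{-2}$. Then $\EE Y_b^2\leq\ee^{6A}$, so Doob's inequality gives $\EE\max_{k\leq b}Y_k\leq2\ee^{3A}$. Since the increments are independent and $\EE Y_{ib}=1$, the maximum of $Y$ over each block $[ib,(i+1)b]$ has the same mean. At most $1+w\delta^2$ blocks are needed to cover $[0,w]$.
\end{proof}

\end{document}
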